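\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sat}{\operatorname{sat}}

\begin{document}

\title[Classification for arbitrary zero-dimensional systems]{A dynamical classification for crossed products of arbitrary zero-dimensional dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the crossed products of all homeomorphisms of compact metrizable zero-dimensional spaces. Two such $C^*$-algebras are isomorphic if and only if the systems are flux equivalent, if and only if they have the same ordered ideal-related $K$-theory and the same Pimsner--Voiculescu extension class. For fiberwise essentially minimal systems, periodic points allowed, this reduces to strong orbit equivalence and to ordered $K_0$. For transitive systems it reduces to the Murray--von Neumann semigroup. A family of countable subshifts shows that the extension class is needed in general.
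\end{abstract}

\maketitle

\section*{Introduction}

In 1995, Giordano, Putnam, and Skau \cite{GPS95} proved that two minimal Cantor systems have isomorphic crossed products exactly when they are strong orbit equivalent, and exactly when their ordered $K_0$ groups agree. The passage from $K$-theory to isomorphism rests on Putnam's theorem \cite{Putnam90} that these algebras are A$\bT$-algebras of real rank zero, and on Elliott's classification \cite{Elliott93}. Lin and Matui \cite{LM} later added a characterization by approximate conjugacy.

Herman, Putnam, and Skau \cite{HPS} developed the theory of systems with a unique minimal set, and Herstedt \cite{Her21a,Her21b} treated the larger class of fiberwise essentially minimal systems. He showed that in this class $K$-theory determines strong orbit equivalence, and that it determines the crossed product when there are no periodic points. This is the closest earlier result that we know of. Both of its hypotheses are tied to the classification of A$\bT$-algebras. A periodic point destroys real rank zero, and Bezuglyi, Niu, and Sun \cite{BNS} showed that an indecomposable Cantor system with finitely many, but at least two, minimal sets has a crossed product that is not an A$\bT$-algebra. For recent work on the ideals of such algebras, see \cite{Rav}.

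This paper removes both hypotheses. Our main result, Theorem \ref{thmMain}, applies to any two zero-dimensional systems. It says that isomorphism of the crossed products is equivalent to a dynamical relation, which we call ``flux equivalence'' (Definition \ref{defnFlux}). It is also equivalent to the existence of an isomorphism of ordered ideal-related $K$-theory that respects the extension class of the Pimsner--Voiculescu sequence (Definition \ref{defnInvariant}). No classification theorem for $C^*$-algebras is used.

The invariant simplifies in two important cases. For fiberwise essentially minimal systems, Theorem \ref{thmFiberwise} gives Herstedt's classification with periodic points allowed and with $K_1$ omitted. For systems with no nontrivial clopen invariant set, such as irreducible shifts of finite type and all other transitive subshifts, Theorem \ref{thmIndecomposable} shows that the Murray--von Neumann semigroup with the class of the unit is a complete invariant. In general the extension class is necessary: Theorem \ref{thmExample} gives infinitely many non-isomorphic crossed products with the same ordered ideal-related $K$-theory, index maps included.

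In Section 2 we obtain a flux equivalence from $K$-theory, by a back-and-forth argument in the style of Krieger \cite{Krieger80}. Section 3 contains an existence theorem and a uniqueness theorem for elements of the topological full group, and this is where periodic points are dealt with. In Section 4 we combine the two in an intertwining argument modelled on that of Evans and Kishimoto \cite{EK}.

\section{Preliminaries}

This section fixes notation, recalls the earlier classification, and defines flux equivalence.

A \emph{zero-dimensional system} $(X,h)$ is a homeomorphism $h$ of a nonempty compact metrizable totally disconnected space $X$. For a homeomorphism $F$ we write $F_*f=f\circ F^{-1}$. The crossed product $C^*(\bZ,X,h)$ is generated by $C(X)$ and a unitary $u$ with $ufu^*=h_*f$. Given two systems $(X_i,h_i)$, we denote their crossed products by $A_1$ and $A_2$. Partitions are finite and clopen, their elements are called \emph{atoms}, and $C(\sP)$ is the algebra of functions constant on the atoms of $\sP$.

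Let $\sO(X)$ be the lattice of invariant open sets. For $U\in\sO(X)$, let $\bZ[U]$ be the group of $f\in C(X,\bZ)$ that vanish outside $U$. Put $\sat(E)=\bigcup_n h^n(E)$, and let $\sat(f)=\sat(\{f\neq0\})$. We write
\[
\partial f=\partial_h f=h_*f-f .
\]
The \emph{line} of $x\in X$ is a copy of $\bZ$ in which the position $i$ is labelled by $h^i(x)$. It is infinite even when $x$ is periodic. An \emph{$E$-position} is a position whose label is in $E$.

\begin{defn}[\cite{Her21a,Her21b}]
Let $Z\subset X$ be closed. The triple $(X,h,Z)$ is \emph{fiberwise essentially minimal} if there is a continuous retraction $\psi:X\to Z$ with $\psi\circ h=\psi$ such that each fiber $\psi^{-1}(z)$ contains exactly one minimal set, and this set contains $z$. Two such triples are \emph{strong orbit equivalent} if there is a homeomorphism $X_1\to X_2$ that takes orbits onto orbits and $Z_1$ onto $Z_2$, and whose two orbit cocycles are continuous off $Z_1$.
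\end{defn}

The following is Theorem 4.2 of \cite{Her21b} (we use the arXiv numbering). It is needed only for condition (c) of Theorem \ref{thmFiberwise}.

\begin{thm}\label{thmHerstedt}
Two fiberwise essentially minimal systems are strong orbit equivalent if and only if $(K_0(A_1),K_0(A_1)^+,[1])\cong(K_0(A_2),K_0(A_2)^+,[1])$ and $K_1(A_1)\cong K_1(A_2)$.
\end{thm}

For $f\in\bZ[X]$ with $f\ge0$, the \emph{tokens} of $f$ are the pairs $(x,j)$ with $1\le j\le f(x)$. A \emph{matching} from $f$ to $f'$ is a bijection of tokens of the form $(x,j)\mapsto(h^{n}(x),j')$, where $n$ and $j'$ are specified locally constant functions of $(x,j)$. Its \emph{flux} is the function $k$ whose value at $y$ is the net number of tokens that it carries from positions $\le0$ to positions $>0$ on the line of $y$. Then $k\in\bZ[\sat(f)]$ and $\partial k=f'-f$. The converse also holds.

\begin{lemma}\label{lemmaMatching}
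Let $f,f'\ge0$ satisfy $\sat(f)=\sat(f')=U$, and suppose that $f'-f=\partial k$ with $k\in\bZ[U]$. Then there is a matching from $f$ to $f'$ with flux $k$.
\end{lemma}

\begin{proof}
On the line of $x$, define $s$ by $s(0)=0$ and $s(i)-s(i-1)=f(h^ix)$, and put $s'(i)=s(i)-k(h^ix)$. Then $s'(i)-s'(i-1)=f'(h^ix)$. Number the tokens of $f$ at position $i$, in order, by the integers in $(s(i-1),s(i)]$, and those of $f'$ by the integers in $(s'(i-1),s'(i)]$.

If the forward limit set of $x$ meets $U$, then it meets the supports of both $f$ and $f'$, so $s(i)$ and $s'(i)$ tend to infinity. Otherwise $k(h^ix)=0$ for large $i$. In both cases $\sup s=\sup s'$, and likewise $\inf s=\inf s'$. We may therefore match tokens that have the same number. Moving the origin of the line shifts both numberings by the same constant, and the partner of a token is determined by finitely many values of $f$, $f'$, and $k$. So this is a matching, and its flux at $x$ is $s(0)-s'(0)=k(x)$.
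\end{proof}

\begin{defn}\label{defnFlux}
A \emph{flux equivalence} from $(X_1,h_1)$ to $(X_2,h_2)$ consists of a homeomorphism $F:X_1\to X_2$ that carries $\sO(X_1)$ onto $\sO(X_2)$ and a group isomorphism $\Lambda:\bZ[X_1]\to\bZ[X_2]$ such that
\begin{enumerate}[(a)]
\item $\Lambda(\bZ[U])=\bZ[F(U)]$ for all $U\in\sO(X_1)$;
\item $F_*\partial_{h_1}=\partial_{h_2}\Lambda$.
\end{enumerate}
\end{defn}

By Lemma \ref{lemmaMatching}, this says that for each clopen set $E$ one can carry $F(E)$ onto $F(h_1E)$ along $h_2$-orbits, with a flux $\Lambda\chi_E$ that depends additively and invertibly on $E$. Flux equivalences can be inverted and composed. By (a), they restrict to closed invariant subsets.

\begin{lemma}\label{lemmaNormalize}
For a flux equivalence, $\Lambda1$ is an invariant function with values $\pm1$. After replacing $h_2$ by $h_2^{-1}$ on a clopen invariant set, which does not change $A_2$, one can arrange that $\Lambda1=1$.
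\end{lemma}

\begin{proof}
By (b), $\Lambda1$ is invariant. The restriction of $\Lambda$ to a minimal set maps the constants onto the constants, so $\Lambda1=\pm1$ there. Every orbit closure contains a minimal set, so $\Lambda1=\pm1$ everywhere. On the set where $\Lambda1=-1$, replace $h_2$ by $h_2^{-1}$ and $\Lambda$ by $-(h_2)_*\Lambda$.
\end{proof}

\section{$K$-Theory}

Here we define the invariant and show that it determines the flux equivalence class. For the ordered group $K_0$ of a general zero-dimensional system, see \cite{BH}.

For $U\in\sO(X)$ let $I_U=C_0(U)\rtimes\bZ$. The Toeplitz extension of Pimsner and Voiculescu \cite{PV} is an exact sequence $0\to J_U\to\sT_U\to I_U\to0$, natural in $U$. Here $J_U\cong C_0(U)\otimes\mathcal K$, and the inclusion $C_0(U)\to\sT_U$ is an isomorphism on $K$-theory. Thus $K_1(J_U)=K_1(\sT_U)=0$, and the six-term sequence is
\begin{equation}\label{eqPV}
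0\to K_1(I_U)\to\bZ[U]\xrightarrow{\ \partial\ }\bZ[U]\to K_0(I_U)\to0 .
\end{equation}
The map onto $K_0(I_U)$ is induced by inclusion, and we write it as $f\mapsto[f]$. We regard \eqref{eqPV} as an exact sequence of functors on $\sO(X)$.

The ideals $I_U$ are exactly the ideals generated by projections (in matrix algebras over the crossed product). Indeed, a projection is homotopic to its images under the dual action, so such an ideal is invariant under that action, and the invariant ideals are the $I_U$. Conversely, $I_U$ has an approximate identity of projections.

For $U=X$, part (a) of the next lemma is due to Boyle and Handelman \cite{BH}. We include a proof.

\begin{lemma}\label{lemmaPositive}
Let $U\in\sO(X)$.
\begin{enumerate}[(a)]
\item $K_0(I_U)^+=\{[f]: f\in\bZ[U],\ f\ge0\}$.
\item Suppose that $U=\sat(E)$ with $E$ clopen, and that $[\chi_E]\in K_0(I_U)$ comes from $K_0(I_V)$ for an invariant open set $V\subset U$. Then $V=U$.
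\end{enumerate}
\end{lemma}

\begin{proof}
(a) First let $U=X$, and suppose that $[f]$ is the class of a projection. Given a partition $\sP$ with $f\in C(\sP)$, draw an edge of weight $f(E)$ from the atom $E$ to the atom $E'$ whenever $h(E)\cap E'\ne\varnothing$. If no cycle has negative weight, let $k(E)$ be the least weight of a path ending at $E$. Then $f+k-k\circ h\ge0$, and we are done.

Otherwise, there are negative cycles for a sequence of partitions with mesh tending to zero. They give cyclic pseudo-orbits, of lengths $l_n$ and with errors tending to zero, over which $f$ has negative sum. Evaluation on these pseudo-orbits, together with the cyclic shift matrices, defines a homomorphism $C^*(\bZ,X,h)\to\prod M_{l_n}/\bigoplus M_{l_n}$. The induced map $K_0\to\prod\bZ/\bigoplus\bZ$ sends $[f]$ to the sequence of these negative sums, and sends a projection to a sequence of ranks. This is a contradiction.

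For $U\neq X$, collapse $X\setminus U$ to a fixed point $\infty$. The first case gives $f+\partial k\ge0$ on the quotient, and we subtract the constant $k(\infty)$ from $k$.

(b) There is $k\in\bZ[U]$ with $\chi_E=\partial k$ off $V$. Suppose that $y\in E\setminus V$. Along the orbit of $y$, the function $k$ is monotone and not constant, so it has a nonzero limit at one end. The corresponding limit set is an invariant subset of $U\setminus V$ on which $k$ is constant. It therefore misses $E$, which is impossible since $U=\sat(E)$.
\end{proof}

\begin{defn}\label{defnInvariant}
An \emph{isomorphism of ideal-related $K_0$} from $A_1$ to $A_2$ is a lattice isomorphism $U\mapsto U'$ from $\sO(X_1)$ to $\sO(X_2)$ together with isomorphisms $\theta_U:K_0(I_U)\to K_0(I_{U'})$ that are natural in $U$, map positive cones onto positive cones, and satisfy $\theta_{X_1}[1]=[1]$.

A \emph{PV-isomorphism} consists of such data together with natural isomorphisms $K_1(I_U)\to K_1(I_{U'})$ under which the two sequences \eqref{eqPV} are equivalent. This means that there is an exact sequence of functors
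\begin{equation}\label{eqRoof}
0\to K_1(I_U)\to D_1(U)\xrightarrow{\ d\ }D_0(U)\to K_0(I_U)\to0
\end{equation}
with a natural chain map to the first sequence that is the identity on the end terms, and one to the second that is given there by the chosen isomorphisms.
\end{defn}

The last condition is the usual criterion for equality of the two classes in the Yoneda group $\operatorname{Ext}^2(K_0,K_1)$ of the category of functors from $\sO(X_1)$ to abelian groups. Obstruction classes of this kind were introduced by Bentmann and Meyer \cite{BM} for classification up to equivariant $KK$-equivalence.

\begin{prop}\label{propInvariance}
An isomorphism $\Phi:A_1\to A_2$ induces a PV-isomorphism.
\end{prop}

\begin{proof}
Since $\Phi$ preserves the ideals generated by projections, it defines $U'$ by $\Phi(I_U)=I_{U'}$. Let $\mathcal E_U\subset\sT_U\oplus\sT_{U'}$ consist of the pairs whose images in $I_U$ and $I_{U'}$ correspond under $\Phi$. It is an extension of $\sT_U$ by $J_{U'}$, so $K_1(\mathcal E_U)=0$. The six-term sequence of $0\to J_U\oplus J_{U'}\to\mathcal E_U\to I_U\to0$ is then a sequence \eqref{eqRoof}, and the coordinate projections give the two chain maps.
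\end{proof}

Fix an isomorphism $\theta$ of ideal-related $K_0$, and write $\partial_i=\partial_{h_i}$. A \emph{link} is an increasing family of subgroups $L(U)$ of an abelian group $L(X_1)$, with homomorphisms
\[
j_1:\bZ[U]\to L(U),\quad j_2:\bZ[U']\to L(U),\quad q_1:L(U)\to\bZ[U],\quad q_2:L(U)\to\bZ[U'],
\]
natural in $U$. We require, for each $U$, that $q_1$ and $q_2$ are onto, that $q_ij_i=\partial_i$, that $\ker q_1=\operatorname{im}j_2$ and $\ker q_2=\operatorname{im}j_1$, and that $\theta_U[q_1m]=[q_2m]$ for $m\in L(U)$. There is always the \emph{trivial link}
\[
L(U)=\{(f,f')\in\bZ[U]\oplus\bZ[U']:\theta_U[f]=[f']\},\qquad j_1k=(\partial_1k,0),\quad j_2k=(0,\partial_2k).
\]

\begin{lemma}\label{lemmaBackForth}
Given a link, there are a homeomorphism $F:X_1\to X_2$ with $F(U)=U'$ for all $U$, and a homomorphism $\mu:\bZ[X_1]\to L(X_1)$ with $\mu(\bZ[U])\subset L(U)$, $q_1\mu=\id$, and $q_2\mu=F_*$. In particular, $\theta_U[f]=[F_*f]$ for $f\in\bZ[U]$.
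\end{lemma}

\begin{proof}
Call $(E,G,m)$ a \emph{triple} if $E\subset X_1$ and $G\subset X_2$ are nonempty clopen sets, $\sat(G)=\sat(E)'$, $m\in L(\sat(E))$, $q_1m=\chi_E$, and $q_2m=\chi_G$. Since $\theta$ preserves $[1]$, there is a triple $(X_1,X_2,m)$.

Let $(E,G,m)$ be a triple, let $E=\bigsqcup_l E_l$ be a partition, and put $U=\sat(E)$ and $U_l=\sat(E_l)$. Choose $m_l\in L(U_l)$ with $q_1m_l=\chi_{E_l}$. By Lemma \ref{lemmaPositive}(a), we can add an element of $j_2(\bZ[U_l'])$ so that $f_l=q_2m_l\ge0$. By Lemma \ref{lemmaPositive}(b), $\sat(f_l)=U_l'$. Now $m-\sum m_l=j_2k$ for some $k\in\bZ[U']$, so $\chi_G-\sum f_l=\partial_2k$. Lemma \ref{lemmaMatching} gives a matching from $\sum f_l$ to $\chi_G$ with flux $k$. Divide its tokens among the $f_l$, and let $G_l$ and $k_l\in\bZ[U_l']$ be the image and the flux of the $l$th part. Then $(E_l,G_l,m_l+j_2k_l)$ are triples, $G=\bigsqcup G_l$, and $m=\sum(m_l+j_2k_l)$.

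By symmetry, partitions of $G$ can be treated in the same way. Refining alternately along generating sequences of partitions of $X_1$ and $X_2$, we obtain an isomorphism of the Boolean algebras of clopen sets, hence $F$, and an additive map $\mu:\chi_E\mapsto m$. Each $U$ is the union of the first entries $E$ of the chosen triples with $\sat(E)\subset U$, and similarly for $U'$. This gives $F(U)=U'$ and $\mu(\bZ[U])\subset L(U)$.
\end{proof}

\begin{lemma}\label{lemmaFiberwise}
Let $(X,h,Z)$ be fiberwise essentially minimal, and let $U\in\sO(X)$.
\begin{enumerate}[(a)]
\item If $f\in\bZ[U]$, then $f\circ\psi\in\bZ[U]$. If $k\in\bZ[X]$ and $\partial k\in\bZ[U]$, then $k-k\circ\psi\in\bZ[U]$.
\item For two such systems, an isomorphism of ordered $K_0$ groups preserving $[1]$ extends to an isomorphism of ideal-related $K_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $\psi(y)$ lies in both limit sets of $y$. This gives the first statement of (a). It also shows that if $k$ is monotone along the orbit of $y$, then $k$ equals $k(\psi(y))$ on that orbit, which gives the second.

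By (a), $K_0(I_U)\to K_0(I_X)$ is injective. Let $f,f'\ge0$. If $[f]\le n[f']$, then $nf'-f-f''=\partial k$ for some $f''\ge0$ and some $k$. Off $\sat(f')$ the function $k$ is monotone along orbits, so $\partial k=0$ and $f=0$ there. Thus $\sat(f)\subset\sat(f')$. Conversely, this inclusion gives $[f]\le n[f']$ for some $n$, by compactness. Hence $U\mapsto K_0(I_U)^+$ is a lattice isomorphism onto the hereditary submonoids of $K_0(I_X)^+$, and $K_0(I_U)$ is the subgroup generated by $K_0(I_U)^+$. This proves (b).
\end{proof}

\begin{thm}\label{thmKtoFlux}
Let $\theta$ be an isomorphism of ideal-related $K_0$. The two systems are flux equivalent in each of the following cases:
\begin{enumerate}[(a)]
\item $\theta$ is part of a PV-isomorphism;
\item both systems are fiberwise essentially minimal;
\item the only clopen invariant subsets of $X_1$ are $\varnothing$ and $X_1$.
\end{enumerate}
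\end{thm}

\begin{proof}
(a) Let $(\alpha_1,\alpha_0)$ and $(\beta_1,\beta_0)$ be the chain maps from \eqref{eqRoof} to the first and second sequences. Put
\[
L(U)=\big(\bZ[U]\oplus\bZ[U']\oplus D_0(U)\big)\big/\{(\alpha_1e,\beta_1e,-de):e\in D_1(U)\}.
\]
Let $j_1,j_2$ be induced by the first two summands, and let $q_1(f,f',e)=\partial_1f+\alpha_0e$ and $q_2(f,f',e)=\partial_2f'+\beta_0e$. The mapping cones of the two quasi-isomorphisms are exact. Consequently
\[
0\to\bZ[U']\xrightarrow{j_2}L(U)\xrightarrow{q_1}\bZ[U]\to0,\qquad
0\to\bZ[U]\xrightarrow{j_1}L(U)\xrightarrow{q_2}\bZ[U']\to0
\]
are exact. It follows that $L(U)\to L(X_1)$ is injective, so we have a link in which $j_1$ and $j_2$ are injective. Take $F$ and $\mu$ from Lemma \ref{lemmaBackForth}, and define $\Lambda$ and $\Lambda'$ by
\[
\mu\partial_1f-j_1f=j_2\Lambda f,\qquad \mu F_*^{-1}\partial_2f'-j_2f'=j_1\Lambda'f' .
\]
This is possible because the left sides are killed by $q_1$ and $q_2$, respectively. Moreover $\Lambda(\bZ[U])\subset\bZ[U']$ and $\Lambda'(\bZ[U'])\subset\bZ[U]$. Applying $q_2$ to the first equation gives $F_*\partial_1=\partial_2\Lambda$. Putting $f'=\Lambda f$ in the second gives $\Lambda'\Lambda=\id$, and $\Lambda\Lambda'=\id$ by symmetry.

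In the other two cases, take $F$ from the trivial link. Then $F_*\partial_1\bZ[U]=\partial_2\bZ[U']$ for all $U$.

(b) Given $f$, choose $k$ with $\partial_2k=F_*\partial_1f$ and put $\Lambda f=k-k\circ\psi_2+F_*(f\circ\psi_1)$. This does not depend on $k$. The last term is invariant because $F$ preserves clopen invariant sets, so $\partial_2\Lambda f=F_*\partial_1f$. By Lemma \ref{lemmaFiberwise}(a), $\Lambda(\bZ[U])\subset\bZ[U']$. The same formula with the systems interchanged defines the inverse.

(c) Since the lattices are isomorphic, $X_2$ satisfies the same hypothesis and has as many minimal sets as $X_1$. If there is only one, then (b) applies with each $Z_i$ a point. Otherwise every point has a clopen neighborhood $E$ that misses a minimal set, so that $U=\sat(E)\ne X_1$. Invariant functions are constant, so $\partial_1$ and $\partial_2$ are injective on $\bZ[U]$ and $\bZ[U']$. For such $E$, let $\Lambda\chi_E$ be the unique element of $\bZ[U']$ with $\partial_2\Lambda\chi_E=F_*\partial_1\chi_E$. By uniqueness, this is additive under partitions of $E$, so it extends to $\bZ[X_1]$. Again by uniqueness, the map defined in the same way in the other direction is its inverse.
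\end{proof}

\section{Topological Full Groups}

In this section we prove the two approximation results behind the classification, Propositions \ref{propExistence} and \ref{propUniqueness}. For full groups of minimal systems and their index map, see \cite{GPS99} and \cite{Matui06}.

An element $a$ of the \emph{topological full group} $[[h]]$ is a continuous function $n_a:X\to\bZ$ for which $a(x)=h^{n_a(x)}(x)$ is a bijection. The cocycle $n_a$ is part of the data, which matters at periodic points. We say that $a$ is \emph{trivial} at $x$ if $n_a(x)=0$. The element $a$ acts on the line of $x$ by $a_x(i)=i+n_a(h^ix)$, and $u_a=\sum_nu^n\chi_{\{n_a=n\}}$ defines a unitary representation of $[[h]]$ in the crossed product.

The \emph{flux} of $a$ is the endomorphism $\Lambda_a$ of $\bZ[X]$ given by
\[
(\Lambda_af)(x)=\sum_{i\le0<a_x(i)}f(h^ix)-\sum_{a_x(i)\le0<i}f(h^ix).
\]
It maps each $\bZ[U]$ into itself and satisfies
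\begin{equation}\label{eqFlux}
\partial\Lambda_a=a_*-\id,\qquad\Lambda_{ab}=\Lambda_b+\Lambda_ab_*,\qquad\Lambda_h=\id .
\end{equation}
If $a(E)=E$, then
\begin{equation}\label{eqIndex}
(\Lambda_a\chi_E)(x)=|a_x\Omega\setminus\Omega|-|\Omega\setminus a_x\Omega|
\end{equation}
for any set $\Omega$ of $E$-positions that differs finitely from the set of nonpositive ones.

Call $a$ \emph{$\sP$-neutral} if $\Lambda_a\chi_E=0$ for all $E\in\sP$. By \eqref{eqFlux}, such elements preserve every atom and form a group. An element of finite order that preserves every atom is $\sP$-neutral.

Call $a$ a \emph{generator} if every $a_x$ is transitive and $\Lambda_a1=1$. In this case $h$ is locally a power of $a$, so the transformation groupoids of $a$ and $h$ are canonically isomorphic. Thus $[[a]]=[[h]]$, and $C^*(\bZ,X,a)=C^*(\bZ,X,h)$ with standard unitary $u_a$. If $\Lambda^a_c$ denotes the flux of $c$ computed in $(X,a)$, then \eqref{eqFlux} gives
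\begin{equation}\label{eqChain}
\Lambda_c=\Lambda_a\Lambda^a_c .
\end{equation}
It follows that $\Lambda_a$ has inverse $\Lambda_h^a$, so $(\id,\Lambda_a)$ is a flux equivalence from $(X,a)$ to $(X,h)$. A generator $a$ orders each line, by $i\le_a a_x^n(i)$ for $n\ge0$.

The case $\sQ=\{X\}$ of the next lemma is a form of Boyle's theorem on bounded orbit equivalence (see \cite{BT}).

\begin{lemma}\label{lemmaReorder}
Let $b$ be a generator and let $\sQ$ be a partition. There is a $\sQ$-neutral $\sigma$ such that, on every line and for every $E\in\sQ$, the order of the generator $\sigma b\sigma^{-1}$ agrees with the usual order on the $E$-positions. For $\sQ=\{X\}$ this means that $\sigma b\sigma^{-1}=h$.
\end{lemma}

\begin{proof}
Adjacent positions are a bounded number of $b$-steps apart, and $b$ has bounded displacement. So there is $R$ such that the indicator function of $\{j:j\le_bi\}$ is constant on each side of $[i-R,i+R]$. This set is infinite and has infinite complement. By \eqref{eqIndex} and $\Lambda_b1=1$, it is the left side that it contains.

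For an $E$-position $i$, let $\Omega_i$ and $\Omega_i'$ be the sets of $E$-positions $j$ with $j\le_bi$ and with $j\le i$, respectively. They differ only in $[i-R,i+R]$. Hence there is a unique $E$-position $\sigma(i)$ with $|\Omega_i\setminus\Omega'_{\sigma(i)}|=|\Omega'_{\sigma(i)}\setminus\Omega_i|$, and it lies in that interval and is determined locally. Exchanging the two orders gives the inverse map. So $\sigma$ is an element of $[[h]]$ that carries $\le_b$ to $\le$ on the $E$-positions. It maps $\Omega_i$ onto $\Omega'_{\sigma(i)}$, so it is neutral by \eqref{eqIndex}.
\end{proof}

We say that $a$ is \emph{cut} at $x$ if $a_x$ preserves $\{i\le0\}$. The set of such $x$ is clopen. If it meets every orbit, then by compactness it does so with bounded gaps, and $a$ has finite order. The next lemma reduces the construction of cuts to minimal sets.

\begin{lemma}\label{lemmaPatch}
Let $c(t_1,\dots,t_s)$ be a word in the variables $t_l^{\pm1}$ and in fixed elements of $[[h]]$, and let $\sP_1,\dots,\sP_s$ be partitions. Suppose that for each minimal set $M$ there are $\sP_l$-neutral elements $t_{M,l}\in[[h|_M]]$ of finite order for which the word is cut at some point of $M$. Then there are $\sP_l$-neutral elements $t_l\in[[h]]$ of finite order for which it is cut at some point of every orbit.
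\end{lemma}

\begin{proof}
First extend each $t_{M,l}$ to $X$. There is a partition of $M$, finer than $\sP_l$, into finitely many families $\{h^i(Y):i\in I_Y\}$ that $t_{M,l}$ permutes cyclically, sending $h^i(Y)$ to $h^{i'}(Y)$ with cocycle $i'-i$. Enlarge each $Y$ to a clopen subset of $X$, so slightly that all these sets stay disjoint and inside atoms. Use the same cocycles on them, and the cocycle $0$ elsewhere.

Let $V_M$ be the clopen set where $c(t_{M,1},\dots,t_{M,s})$ is cut. The union of the $V_M$ meets every minimal set, hence every orbit. By compactness, so does a finite union $V_{M_1}\cup\dots\cup V_{M_k}$. The sets
\[
Z_i=V_{M_i}\setminus\sat(V_{M_1}\cup\dots\cup V_{M_{i-1}})
\]
are compact, and every orbit meets exactly one of them. Choose $R$ so large that, when the $t_l$ have displacement no larger than that of the finitely many $t_{M_i,l}$, whether the word is cut at $x$ depends only on the cocycles at $h^j(x)$ for $|j|\le R$.

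Fix $l$. Let $Z_{i,l}$ be the smallest $t_{M_i,l}$-invariant set containing $\bigcup_{|j|\le R}h^j(Z_i)$. These sets are compact and, as $i$ varies, disjoint. So they have disjoint clopen neighborhoods $W_{i,l}$ with $W_{i,l}$ invariant under $t_{M_i,l}$. Let $t_l$ equal $t_{M_i,l}$ on $W_{i,l}$ and be trivial elsewhere. Then the word is cut at every point of every $Z_i$.
\end{proof}

For minimal systems and $\sP=\{X\}$, a decomposition of the following kind is in \cite{Matui06}.

\begin{lemma}\label{lemmaTwo}
Every $\sP$-neutral $w\in[[h]]$ is a product of two $\sP$-neutral elements of finite order. If $w$ is trivial outside a union of atoms, the factors can be taken trivial there too.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lemmaPatch} to the word $tw$. Let $M$ be a minimal set and let $x\in M$.

Suppose that $M$ is infinite. For each atom $E$, the map $w_x$ moves as many $E$-positions from $\{i\le0\}$ to $\{i>0\}$ as in the other direction. Pair off their images. Since $x$ is not periodic, the exchange of these pairs is realized by an involution $t$ supported on the corresponding translates of a small neighborhood of $x$. Then $tw$ is cut at $x$.

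Suppose that $M$ has $p$ points. Choose a permutation $\tau$ of $M$ whose cycles are the nonempty sets $E\cap M$. Let $\gamma\in[[h|_M]]$ be the element that induces $\tau w$ on $M$ and preserves the positions $\{1,\dots,p\}$ on the line of $x$. It has finite order and preserves atoms, so $t=\gamma w^{-1}$ is neutral and induces $\tau$. The sum of $n_t$ over the cycle $E\cap M$ equals the sum of $\Lambda_t\chi_E$ over $M$, which is zero. So $t$ has finite order, and $tw=\gamma$ is cut at $x$.

Lemma \ref{lemmaPatch} now gives a neutral $t\in[[h]]$ such that $t$ and $tw$ have finite order, and $w=t^{-1}(tw)$. For the last statement, restrict both factors to the union of atoms.
\end{proof}

The next proposition extends the approximate conjugacy theorem of \cite{LM} to arbitrary systems, with control of the flux.

\begin{prop}\label{propExistence}
Let $(\id,\Lambda)$ be a flux equivalence from $(X,g)$ to $(X,h)$ with $\Lambda1=1$, and let $\sP$ be a partition. There is a generator $b\in[[h]]$ with $\Lambda_b\chi_E=\Lambda\chi_E$ for all $E\in\sP$.
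\end{prop}

\begin{proof}
Call any $b\in[[h]]$ satisfying these equations \emph{admissible}. Then $b(E)=g(E)$ for $E\in\sP$ and $\Lambda_b1=1$, and $bw$ is admissible whenever $w$ is $\sP$-neutral. Applying Lemma \ref{lemmaMatching} to $\chi_E$, $\chi_{g(E)}$, and $\Lambda\chi_E$ for each atom gives an admissible element $b_0$. We have to make it transitive on lines.

\emph{Step 1: minimal systems.} Suppose that $h$, and hence $g$, is minimal. Fix $E\in\sP$. Let $b_1$ be admissible for a partition finer than both $\sP$ and the levels of the first return towers of $g$ over $E$. Then $b_1$ runs through these towers as $g$ does. Let $r$ and $r'$ be the first return maps of $b_1$ and $h$ to $E$, extended trivially. Summing over levels gives $\Lambda_r\chi_E=\Lambda_{b_1}1=1=\Lambda_{r'}\chi_E$, so $r^{-1}r'$ is $\sP$-neutral. Every orbit of the admissible element $b_1r^{-1}r'$ meets $E$, and its first return map is $r'$. It is therefore a generator.

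\emph{Step 2: one infinite orbit.} Return to the general case. For each minimal set $M$, Step 1 and Lemma \ref{lemmaReorder} give elements $w_M,\sigma_M\in[[h|_M]]$ with $b_0w_M=\sigma_Mh\sigma_M^{-1}$ on $M$, where $w_M$ is $\sP$-neutral and $\sigma_M$ is $\{M\}$-neutral. Factor both by Lemma \ref{lemmaTwo}, and apply Lemma \ref{lemmaPatch} to the four factors and the word
\[
c=\sigma^{-1}b_0w\sigma h^{-1}.
\]
We obtain $\sigma$ and a $\sP$-neutral $w$ in $[[h]]$ such that $c$ is cut with bounded gaps on every line. At each cut, $ch$ moves exactly one position across to the right and none to the left. So $ch$ has exactly one infinite orbit on each line, and its other orbits lie between consecutive cuts. Thus $b_0w=\sigma(ch)\sigma^{-1}$ belongs to the set $\mathcal B$ of admissible elements that have exactly one infinite orbit on each line, and whose finite orbits on lines have bounded length.

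\emph{Step 3: removing finite orbits.} For $b\in\mathcal B$, let $C(b)$ be the clopen set of $x$ for which the $b_x$-orbit of $0$ is finite. The restriction of $b$ to $C(b)$ has finite order. Given $n\in\bZ$ and $E\in\sP$, put
\[
Y=\{y\in E\cap C(b):h^n(y)\in E\setminus C(b)\}.
\]
Choose a clopen $Y'\subset Y$ that contains exactly one point of each $b$-cycle meeting $Y$, and let $t$ be the involution exchanging $y\in Y'$ with $h^n(y)$. Then $bt\in\mathcal B$. Indeed, the cycles meeting $Y$ are spliced into the infinite orbit, and the other cycles are unchanged.

Starting from $b=b_0w$, perform these operations in sequence, using each pair $(n,E)$ infinitely often. The sets $C(\cdot)$ decrease to a compact $b$-invariant set $C$. If $y\in C\cap E$ and $h^n(y)\in E$, then $h^n(y)\in C$, since otherwise $y$ would be removed at some stage. Suppose that an $h$-orbit $O$ meets $C$. Then $C\cap O=D\cap O$ for a union $D$ of atoms, so $D\cap\overline O$ is $b$-invariant. The set $\overline O$ is invariant under both $b$ and $g$, and $b(D)=g(D)$. So $D\cap\overline O$ is a closed $g$-invariant set, and is therefore $h$-invariant. This gives $O\subset C$, although $b$ has an infinite orbit on each line.

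Hence $C=\varnothing$. By compactness, $C(\cdot)$ is empty after finitely many operations, and we have reached a generator.
\end{proof}

We turn to uniqueness. The \emph{$\sP$-name} of $x$ under $a$ is the sequence of atoms containing the points $a^n(x)$. The next lemma is a version of Berg's technique \cite{Berg}, which was brought into this subject by Putnam \cite{Putnam90}.

\begin{lemma}\label{lemmaBerg}
Let $a,w\in[[h]]$ and $N\ge2$, and let $S$ be a clopen set such that $S,a(S),\dots,a^{N-1}(S)$ are disjoint. Partition $S$ according to the $\sP$-name under $a$ at times $0,\dots,N-1$. Suppose that $w$ is trivial off $S$ and has zero flux on each piece. Then there is a unitary $z$ commuting with $C(\sP)$ such that $\|zu_az^*-u_{wa}\|\le2\pi/(N-1)$.
\end{lemma}

\begin{proof}
Write $w=t_1t_2$ as in Lemma \ref{lemmaTwo}. The unitaries $u_{t_l}$ have finite spectrum, so $u_{t_l}=e^{iH_l}$ where $\|H_l\|\le\pi$, $H_l=\chi_SH_l\chi_S$, and $H_l$ commutes with the characteristic function of each piece. The path $v_s=e^{isH_1}e^{isH_2}$ from $v_0=1$ to $v_1=u_w$ is $2\pi$-Lipschitz. Put $s_j=1-j/(N-1)$ and
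\[
z=\prod_{j=0}^{N-1}u_a^jv_{s_j}u_a^{-j}.
\]
The factors are supported on the disjoint sets $a^j(S)$, and each commutes with $C(\sP)$. Since $s_{N-1}=0$,
\[
zu_az^*u_a^*=u_w\prod_{j=1}^{N-1}u_a^jv_{s_j}v_{s_{j-1}}^*u_a^{-j},
\]
and this is within $2\pi/(N-1)$ of $u_w$.
\end{proof}

In the presence of periodic points one cannot make all towers tall. The following variant of Krieger's marker lemma \cite{Krieger82} ensures that the short towers are entered only rarely.

\begin{lemma}\label{lemmaMarker}
Let $\sP$ be a partition and let $N\ge2$. There is a clopen set $B=B_0\sqcup D_1\sqcup\dots\sqcup D_r$ meeting every orbit, and a system of first return towers over $B$ whose levels form a partition $\sQ$ finer than $\sP$, such that:
\begin{enumerate}[(a)]
\item Each $D_i$ is the base of a single tower $T_i$, of height $p_i$, and $h^{p_i}(D_i)\subset D_i\cup B_0$.
\item For $\alpha\in\sP^N$, let $B_\alpha$ be the set of points of $B$ whose $\sP$-name at times $0,\dots,N-1$ is $\alpha$. Then $B_\alpha$ and $h^{-1}(B_\alpha)$ are unions of atoms of $\sQ$.
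\item For $S=B_0\cup\bigcup_i\{x\in D_i:h^{-1}(x)\notin T_i\}$, the sets $S,h(S),\dots,h^{N-1}(S)$ are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=10N^2$. Let $\omega_1,\dots,\omega_r$ represent the shift orbits of periodic sequences in $\sP^{\bZ}$ of least period less than $N$, and let $p_i$ be the least period of $\omega_i$. Let $Y_i$ be the set of points whose name agrees with $\omega_i$ on $[-m,m]$. Put $D_i=\bigcup_{k=0}^{N-1}h^{kp_i}(Y_i)$ and $D=\bigcup D_i$, discarding empty sets.

Claim ($\ast$): If $x\in D_i$ and $h^j(x)\in D_{i'}$ with $0\le j\le3N$, then $i=i'$ and $p_i\mid j$. If also $j>0$, then $h^{p_i}(x)\in D_i$.

To see this, write $x=h^{kp_i}(y)$ and $h^j(x)=h^{k'p_{i'}}(y')$ with $y\in Y_i$, $y'\in Y_{i'}$, and $0\le k,k'<N$. The windows around $y$ and $y'$ overlap in more than $2N$ places. Two sequences of period less than $N$ that agree on $2N$ consecutive places are equal, and this gives the first statement. The second is clear if $k<N-1$. If $k=N-1$, then $y'$ follows $y$ by a positive multiple of $p_i$. The union of the two windows then shows that $h^{p_i}(y)\in Y_i$, which proves ($\ast$).

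Let $W=\bigcup_i(h^{p_i}(D_i)\setminus D_i)$. By ($\ast$), $W$ is disjoint from $D$, and the first return time to $D\cup W$ is $p_i$ on $D_i$ and at least $N$ on $W$. Now go through the cylinder sets $C$ determined by the name on $[-m-N,m+N]$. If the word of $C$ has a period less than $N$, then every point of $C$ is within $N$ steps of $D$, and we do nothing. Otherwise $C,\dots,h^{N-1}(C)$ are disjoint. In that case we add to the set built so far, which is initially $D\cup W$, those points of $C$ that are at least $N$ steps from it in both directions.

The resulting set $B$ meets every orbit. The return time to $B$ is $p_i$ on $D_i$ and at least $N$ on $B_0=B\setminus D$. Split $B_0$ according to the return time $J$ and the name on $[0,J+N)$. Then (a) holds. So does (b), because the names of points of $D_i$ agree with $\omega_i$ on $[0,2N]$. Finally, if $x\in D_i$ and $h^{-1}(x)\notin T_i$, then $x\in Y_i$. Hence $x,\dots,h^{N-1}(x)$ all lie in $T_i$, and (c) follows.
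\end{proof}

\begin{prop}\label{propUniqueness}
Let $\sP$ be a partition and let $\eps>0$. There is a partition $\sQ'$ with the following property. If $b\in[[h]]$ is a generator and $\Lambda_b\chi_E=\chi_E$ for all $E\in\sQ'$, then there is a unitary $z\in C^*(\bZ,X,h)$ commuting with $C(\sP)$ such that $\|zu_bz^*-u\|<\eps$.
\end{prop}

\begin{proof}
Choose $N$ with $4\pi/(N-1)<\eps$, adopt the notation of Lemma \ref{lemmaMarker}, and put $\sQ'=\bigvee_{j=0}^Nh^{-j}(\sQ)$. For $b$ as in the statement, $b^{-j}(E)=h^{-j}(E)$ for $E\in\sQ$ and $0\le j\le N$. Replace $b$ by $\sigma b\sigma^{-1}$, with $\sigma$ from Lemma \ref{lemmaReorder}. This is harmless, since $u_\sigma$ commutes with $C(\sP)$. Put $v=bh^{-1}$. We now have:
\begin{enumerate}[(i)]
\item The same words of length $N+1$ occur in the $\sQ$-names under $b$ and under $h$.
\item If $E$ and $h^{-1}(E)$ are unions of atoms of $\sQ$, then $\Lambda_v\chi_E=0$. This follows from \eqref{eqFlux}, since $\sigma$ is $\sQ$-neutral.
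\item The orders $\le_b$ and $\le$ agree on the $E$-positions for each $E\in\sQ$.
\end{enumerate}
By (i), the set $S'=B_0\cup\bigcup_i\{x\in D_i:b^{-1}(x)\notin T_i\}$ has $S',\dots,b^{N-1}(S')$ disjoint. Also by (i), the $\sP$-name under $b$ of each point of $B_\alpha$ begins with $\alpha$. By (ii), $v$ has zero flux on each $B_\alpha$, and in particular preserves it.

Let $E$ be a level that is not a base. By (ii) and (iii), $v$ acts on the $E$-positions as an order-preserving bijection with zero flux, so it is trivial on $E$. Thus $v$ is trivial off $B$, and $b=h$ below the top of every tower.

Let $x\in D_i\setminus S$. Then $x^-=h^{-p_i}(x)$ is the $D_i$-position immediately before $x$. We have $v(x)=b^{p_i}(x^-)$, which lies in $D_i\cup B_0$ by (i). If it lies in $D_i$, it is the next $D_i$-position after $x^-$ in the order $\le_b$, so by (iii) $v$ is trivial at $x$. If it lies in $B_0$, then $x\in S'$. For otherwise $b^{-p_i}(x)$ would be the $D_i$-position before $x$, namely $x^-$, and we would have $v(x)=x$. Hence
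\[
R=\{x\in B\setminus S:v(x)\in B_0\}
\]
is a clopen subset of $S'\setminus B_0$, and $v$ is trivial off $S\cup R$.

Let $t$ be the involution that equals $v$ on $R$, equals $v^{-1}$ on $v(R)$, and is trivial elsewhere. It is trivial off $S'$ and preserves each $B_\alpha$, so Lemma \ref{lemmaBerg} applies to $b$, $t$, and $S'$. The element $w=tv$ is trivial off $S$ and has zero flux on each $B_\alpha$, so Lemma \ref{lemmaBerg} applies to $h$, $w$, and $S$. Since $tb=wh$, both $u_b$ and $u$ can be conjugated to within $2\pi/(N-1)$ of $u_{tb}$ by unitaries commuting with $C(\sP)$.
\end{proof}

\section{The Dynamical Classification Theorem}

It remains to turn a flux equivalence into an isomorphism. The main theorem and its two special cases then follow, and we end by showing that the invariant cannot be reduced to $K$-groups.

\begin{thm}\label{thmFluxToIso}
Flux equivalent zero-dimensional systems have isomorphic crossed products.
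\end{thm}

\begin{proof}
By Lemma \ref{lemmaNormalize}, we may assume that $(\id,\Lambda)$ is a flux equivalence from $(X,g)$ to $(X,h)$ with $\Lambda1=1$. For a generator $a$ of $[[h]]$ put $\Theta_a=\Lambda_a$, and for a generator $a$ of $[[g]]$ put $\Theta_a=\Lambda\Lambda^g_a$. In both cases $(\id,\Theta_a)$ is a flux equivalence from $(X,a)$ to $(X,h)$ with $\Theta_a1=1$. Say that $a$ and $a'$ \emph{agree} on $\sQ$ if $\Theta_a\chi_E=\Theta_{a'}\chi_E$ for all $E\in\sQ$. This implies $a(E)=a'(E)$.

Proposition \ref{propExistence} shows that a generator of either group agrees on any given partition with some generator of the other. If $a$ and $a'$ belong to the same group, then $\Lambda^a_{a'}=\Theta_a^{-1}\Theta_{a'}$ by \eqref{eqChain}. So agreement on a partition is precisely the hypothesis of Proposition \ref{propUniqueness} for the system $(X,a)$.

Let $A^{(n)}$ be the crossed product of $g$ for even $n$ and that of $h$ for odd $n$. Fix dense sequences in both algebras. We construct generators $a_n$, of $[[g]]$ for even $n$ and of $[[h]]$ for odd $n$, together with partitions $\sP_n,\sQ_n$, numbers $\eps_n>0$, and unitaries $y_n\in A^{(n)}$. Start with $a_0=g$ and $y_0=y_1=1$. Given $a_n$ and $y_n$, make the following choices.

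The algebra $A^{(n)}$ is generated by $C(X)$ and $u_{a_n}$. Choose $\sP_n$, finer than the earlier partitions and of mesh less than $2^{-n}$, such that each of the first $n$ terms of the dense sequence is within $2^{-n}$ of a finite sum
\[
\sum_l(y_nf_ly_n^*)(y_nu_{a_n}y_n^*)^l,\qquad f_l\in C(\sP_n).
\]
Choose $\eps_n$, at most half of its predecessor, so small that these sums change by less than $2^{-n}$ when $y_nu_{a_n}y_n^*$ is replaced by a unitary within $2\eps_n$ of it. Choose $\sQ_n$ finer than $\sP_n$, than $a_n^{-1}(\sP_n)$, and than the partition that Proposition \ref{propUniqueness} gives for $(X,a_n)$, $\sP_n$, and $\eps_n$. Let $a_{n+1}$ be a generator of the other group that agrees with $a_n$ on $\sQ_n$.

If $n\ge1$, then $a_{n+1}$ agrees with $a_{n-1}$ on $\sQ_{n-1}$. So there is a unitary $z\in A^{(n-1)}$ commuting with $C(\sP_{n-1})$ such that $\|zu_{a_{n+1}}z^*-u_{a_{n-1}}\|<\eps_{n-1}$. Put $y_{n+1}=y_{n-1}z$. This completes the construction.

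For each clopen set $E$, the sequences $a_n(E)$ and $a_n^{-1}(E)$ are eventually constant. Hence $a_n$ converges uniformly to a homeomorphism $a$, and $a_n^{-1}$ converges to $a^{-1}$. Let $n$ run through the even integers. For locally constant $f$, the sequence $y_nfy_n^*$ is eventually constant, and it is constant from $n$ onward if $f\in C(\sP_n)$. The unitaries $y_nu_{a_n}y_n^*$ converge, and the limit is within $2\eps_n$ of the $n$th term. These limits form a covariant representation of $(X,a)$, so they define a homomorphism
\[
\varphi:C^*(\bZ,X,a)\to C^*(\bZ,X,g).
\]
By the choice of $\sP_n$ and $\eps_n$, its range is dense, so it is surjective.

For injectivity, let $\xi=\sum f_lu^l$ be a finite sum with locally constant coefficients, and let $\|\xi\|_c$ be its norm in $C^*(\bZ,X,c)$. Then $\|\varphi(\xi)\|=\lim\|\xi\|_{a_n}$. The norm $\|\xi\|_c$ is the supremum of the norms in the regular representations on $\ell^2(\bZ)$ at the points of $X$. For a fixed point of $X$ and a fixed finitely supported vector, $\xi$ acts in the same way for $a_n$ as for $a$ once $n$ is large. Therefore $\|\varphi(\xi)\|\ge\|\xi\|_a$, and $\varphi$ is isometric.

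The odd integers give $C^*(\bZ,X,a)\cong C^*(\bZ,X,h)$ in the same way.
\end{proof}

\begin{thm}\label{thmMain}
Let $(X_1,h_1)$ and $(X_2,h_2)$ be arbitrary zero-dimensional systems. The following are equivalent:
\begin{enumerate}[(a)]
\item $C^*(\bZ,X_1,h_1)\cong C^*(\bZ,X_2,h_2)$.
\item There is a PV-isomorphism between the ordered ideal-related $K$-theories of the crossed products.
\item $(X_1,h_1)$ and $(X_2,h_2)$ are flux equivalent.
\end{enumerate}
\end{thm}

\begin{proof}
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(a) are Proposition \ref{propInvariance}, Theorem \ref{thmKtoFlux}(a), and Theorem \ref{thmFluxToIso}.
\end{proof}

\begin{thm}\label{thmFiberwise}
Let $(X_1,h_1,Z_1)$ and $(X_2,h_2,Z_2)$ be fiberwise essentially minimal, with or without periodic points. The following are equivalent:
\begin{enumerate}[(a)]
\item $A_1\cong A_2$.
\item $(K_0(A_1),K_0(A_1)^+,[1])\cong(K_0(A_2),K_0(A_2)^+,[1])$.
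\item The systems are strong orbit equivalent.
\end{enumerate}
\end{thm}

\begin{proof}
Lemma \ref{lemmaFiberwise}(b), Theorem \ref{thmKtoFlux}(b), and Theorem \ref{thmFluxToIso} give (b)$\Rightarrow$(a). Theorem \ref{thmHerstedt} gives (a)$\Rightarrow$(c)$\Rightarrow$(b).
\end{proof}

Let $V(A)$ denote the Murray--von Neumann semigroup of $A$. Let $\overline{[[h]]}$ be the uniform closure of $[[h]]$ in the homeomorphism group. Thus $g\in\overline{[[h]]}$ if and only if for each partition some element of $[[h]]$ maps every atom $E$ onto $g(E)$.

\begin{thm}\label{thmIndecomposable}
Suppose that the only clopen invariant subsets of $X_1$ are $\varnothing$ and $X_1$, as is the case when $h_1$ has a dense orbit. For any zero-dimensional system $(X_2,h_2)$, the following are equivalent:
\begin{enumerate}[(a)]
\item $A_1\cong A_2$.
\item $(V(A_1),[1])\cong(V(A_2),[1])$.
\item There is an isomorphism of ideal-related $K_0$ from $A_1$ to $A_2$.
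\item There is a homeomorphism $F:X_1\to X_2$ with $Fh_1F^{-1}\in\overline{[[h_2]]}$ and $F^{-1}h_2F\in\overline{[[h_1]]}$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (a) implies (b). The hereditary submonoids of $V(A_i)$ are the $V(I)$ for ideals $I$ generated by projections, that is, the $V(I_U)$. Since $K_0(I_U)$ is the Grothendieck group of $V(I_U)$, (b) implies (c). Theorems \ref{thmKtoFlux}(c) and \ref{thmFluxToIso} give (c)$\Rightarrow$(a). Theorem \ref{thmMain} and Lemma \ref{lemmaMatching} give (a)$\Rightarrow$(d). Finally, (d) implies that $F$ matches the invariant open sets and, by \eqref{eqFlux}, that $F_*\partial_1\bZ[U]=\partial_2\bZ[F(U)]$ for all $U$. With Lemma \ref{lemmaPositive}(a), this gives (c).
\end{proof}

By \emph{ordered filtered $K$-theory} we mean the lattice $\sO(X)$, the groups $K_*(I_V/I_U)$ for all $U\subset V$ with their positive cones, the class of the unit, and all the six-term sequences relating these groups.

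\begin{thm}\label{thmExample}
There are countable subshifts $X^1,X^2,\dots$ whose crossed products have isomorphic ordered filtered $K$-theory but are pairwise non-isomorphic.
\end{thm}

\begin{proof}
We use the symbols $0,1$ and four \emph{markers} $a,a',b,b'$, and we let $h$ be the left shift. For $j,n\ge1$, let $x^{j,n}$ be the concatenation over $m\in\bZ$ of the blocks $c_m1^nc_m'0^n$, where
\[
c_m=\begin{cases}a&m<j,\\ b&m\ge j,\end{cases}\qquad
c'_m=\begin{cases}a'&m<0,\\ b'&m\ge0.\end{cases}
\]
Its orbit closure $X^j_n$ consists of its orbit and the periodic orbits $M_n$ of $(a1^na'0^n)^\infty$ and $N_n$ of $(b1^nb'0^n)^\infty$. Let $X^j$ be the closure of $\bigcup_nX^j_n$. Each $X^j_n$ is clopen in $X^j$. The remainder $X_\infty$ consists of the fixed points $0^\infty,1^\infty$ and the orbits of $0^\infty a1^\infty$, $0^\infty b1^\infty$, $1^\infty a'0^\infty$, and $1^\infty b'0^\infty$. Every neighborhood of $X_\infty$ contains all but finitely many of the $X^j_n$.

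\emph{The $K$-theories agree.} Define $F:X^j\to X^{j'}$ to be the identity on $X_\infty$ and on the periodic orbits. Describe each position of $x^{j,n}$ by its nearest marker (the left one in case of a tie) and its offset from that marker. Let $F$ send it to the position of $x^{j',n}$ with the same offset, replacing $c_m$ by $c_{m+j'-j}$ and $c'_m$ by $c'_m$. On $X^j_n$, the map $F$ preserves the coordinates in $(-n/2,n/2)$. It is also the composition of an element of the topological full group with the conjugacy $x^{j,n}\mapsto x^{j',n}$. So $F$ is a homeomorphism, and $g=F^{-1}hF$ equals $h$ on $X_\infty$ and is a generator of the full group of $h$ on each $X_n^j$.

Let $f\in\bZ[X^j]$ be invariant outside an invariant open set $U$. The function $\partial_gf-\partial_hf$ vanishes on $X_\infty$, hence on all but finitely many $X_n^j$. On each of the others it equals $\partial_h(\Lambda_gf-f)$, and $\Lambda_gf=f\Lambda_g1=f$ outside $U$. Therefore
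\begin{equation}\label{eqSame}
\partial_gf-\partial_hf\in\partial_h\bZ[U],
\end{equation}
and the same holds with $g$ and $h$ interchanged. The groups $K_1$ and $K_0$ of $I_V/I_U$ are the kernel and cokernel of $\partial$ on $\bZ[V]/\bZ[U]$. The exponential maps vanish, and up to a universal sign the index maps send $f$ to $[\partial f]$. By \eqref{eqSame}, all of these are the same for $g$ and $h$. So are the positive cones, by Lemma \ref{lemmaPositive}(a) applied to $X^j\setminus U$.

\emph{The algebras differ.} For a marker $c$, let $\chi_c$ be the characteristic function of $\{y:y_0=c\}$, and let $\chi$ be that of $\{y:y_0\in\{a,b,1\}\}$. Then $\partial\chi=\chi_{a'}-\chi_a+\chi_{b'}-\chi_b$. On the orbit of $x^{j,n}$ put
\[
k_a(y)=|\{i>0:y_i=a'\}|-|\{i>0:y_i=a\}|,\qquad k_b(y)=|\{i\le0:y_i=b\}|-|\{i\le0:y_i=b'\}| .
\]
These extend continuously to $X^j_n$, and we extend them by zero to $X^j$. On $X_n^j$ we have $\partial k_c=\chi_{c'}-\chi_c$ for $c\in\{a,b\}$. Also $k_a=0$ on $N_n$ and $k_b=0$ on $M_n$. The function $\chi-k_a-k_b$ is invariant on $X^j_n$, hence constant there, and counting markers gives
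\begin{equation}\label{eqj}
\chi=k_a+k_b+j\quad\text{on }X^j_n .
\end{equation}
Denote the corresponding functions on $X^{j'}$ by $k'_a$ and $k'_b$.

Let $(F,\Lambda)$ be any flux equivalence from $X^j$ to $X^{j'}$. Since $F$ preserves closed invariant sets, $F(M_n)$ is $M_n$ or $N_n$. It follows that $F(X_n^j)=X_n^{j'}$ and that $F$ permutes the orbits in $X_\infty$. Choose $c\in\{a,b\}$ and an infinite set of $n$ for which $F(M_n)$ is the periodic orbit with markers $c,c'$. Passing to the limit, $F$ takes the two orbits of $X_\infty$ marked $a,a'$ to those marked $c,c'$, in some order. So near $X_\infty$ the functions $F_*\chi_a$ and $F_*\chi_{a'}$ are translates of $\chi_c$ and $\chi_{c'}$, in some order. Thus for large $n$,
\[
F_*(\chi_{a'}-\chi_a)=\eta(\chi_{c'}-\chi_c)+\partial\rho\quad\text{on }X_n^{j'},
\]
where $\eta=\pm1$ and $\rho$ is a fixed integer combination of translates of $\chi_c$ and $\chi_{c'}$.

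For large $n$ in our set, $\Lambda k_a$ and $\eta k_c'+\rho$ have the same image under $\partial$ on $X_n^{j'}$, and both vanish on $F(N_n)$. They are therefore equal on $X_n^{j'}$. On $F(M_n)$ we have $\Lambda k_b=0$ and $k_c'=\chi-j'$, so \eqref{eqj} gives
\[
\Lambda\chi=j\Lambda1+\eta(\chi-j')+\rho\quad\text{on }F(M_n).
\]
By continuity this holds at both fixed points, where $\rho=0$. By Lemma \ref{lemmaNormalize}, $\Lambda1$ is a constant $\eps=\pm1$ on $X_\infty$. Restricting $\Lambda$ to the fixed points shows that $\Lambda\chi$ equals $\eps$ at $F(1^\infty)$ and $0$ at $F(0^\infty)$. Adding the two equations gives $\eps=2j\eps+\eta(1-2j')$, so $|2j-1|=|2j'-1|$ and $j=j'$. Theorem \ref{thmMain} completes the proof.
\end{proof}

\begin{rmk}
The definition of strong orbit equivalence makes sense whenever $Z$ is a closed set meeting each minimal set once, but it cannot replace flux equivalence in Theorem \ref{thmMain}. Let $X$ consist of two fixed points $p,q$ and two $h$-orbits running from $p$ to $q$, and let $g$ be obtained by reversing one of these orbits. The identity is an orbit map whose cocycles are continuous off $Z=\{p,q\}$. For $h$ there is a nonzero function $\partial k\ge0$, while for $g$ there is none. So the systems are not flux equivalent, and their crossed products are not isomorphic. We do not know whether flux equivalence always implies orbit equivalence.
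\end{rmk}

\end{document}
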